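# Regularity and energy transfer for random Alfvén waves almost up to the kinetic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider ideal incompressible magnetohydrodynamics near a constant magnetic field, for perturbations of amplitude $\varepsilon$ that do not decay in space. Classical estimates give smooth solutions for times of order $\varepsilon^{-1}$, whereas Iroshnikov and Kraichnan predicted that random waves need a time of order $\varepsilon^{-2}$ to distort one another. We prove this prediction up to logarithmic factors, for homogeneous Gaussian data on a large torus in any dimension $d\ge2$, without any dissipation. On the same range of times, energy is transferred at the rate given by the three-wave collision integral. Both results follow from a deterministic lifespan criterion involving only line integrals of the data. The proof writes the equations as a wave map with values in a group of diffeomorphisms, which is estimated by Young integration.

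**MSC2020 subject classification:** 35Q35, 76W05, 76F55, 35R60.

## 1 Introduction

This paper concerns the ideal incompressible magnetohydrodynamic (MHD) equations near a constant magnetic field $e\in\mathbb R^d$, $|e|=1$. If $v$ is the velocity and $B$ the magnetic field, the Elsässer fields $z^\pm=v\pm(B-e)$ solve
$$\partial_tz^\pm\mp e\cdot\nabla z^\pm+z^\mp\cdot\nabla z^\pm+\nabla p=0,\qquad \operatorname{div}z^\pm=0.\tag{1.1}$$
When one field vanishes, the other is translated along $e$: this is an Alfvén wave. For data of amplitude $\varepsilon$, the local theory [Sch] gives a lifespan of order $\varepsilon^{-1}$. If the data are localised along $e$, the two waves cross once and then separate. Bardos, Sulem and Sulem [BSS] used this to prove global existence; see also [CL, HXY, WZ]. In a homogeneous wave field, however, the collisions never stop.

For that situation, Iroshnikov [Ir] and Kraichnan [Kr] argued that successive collisions add up like a random walk. The relative distortion at time $t$ should then be $\varepsilon\sqrt t$ instead of $\varepsilon t$, and the cascade should take a time $\varepsilon^{-2}$, called the kinetic time. This picture was disputed in [SG] and supported in [NB]. Galtier, Nazarenko, Newell and Pouquet [GNNP] then formally derived the corresponding kinetic equation; see also [SNY].

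Rigorous results of this kind mostly concern semilinear equations. For the nonlinear Schrödinger equation, the onset of kinetic behaviour was established in [BGHS], extended almost to the kinetic time in [CoG, DH1], and to the kinetic time in [DH2]. These proofs sum Picard expansions, and for a quasilinear equation each order of such an expansion loses a derivative. Deng, Ionescu and Pusateri [DIP] overcame this difficulty for gravity water waves, on times shorter than the kinetic time by a power of the amplitude. For (1.1) with homogeneous random data, we know of no earlier result beyond the time $\varepsilon^{-1}$.

Let $z_0^\pm=\varepsilon\xi^\pm$, where $\xi^\pm$ are homogeneous Gaussian fields on a torus of size $L$. Our first result is that, with high probability, the solution is smooth at all times $3\le t\le L$ such that
$$\varepsilon^2\,t\,(\log t)^2\log L\le c.\tag{1.2}$$
If $L=\varepsilon^{-a}$ with $a\geq2$, this gives a lifespan at least $c\,\varepsilon^{-2}|\log\varepsilon|^{-3}$. Our second result is the random walk law: the mean square distance between $z^\pm(t)$ and the free wave is asymptotic to $\sigma_\pm^2\varepsilon^4t$, with an explicit constant. We also identify the change in the energy spectrum to leading order.

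The proof does not sum a Picard series. We compose the flow of the fluid with the flow along the initial magnetic lines. The resulting two-parameter family of diffeomorphisms solves a wave map equation in $1+1$ dimensions, with no loss of spatial derivatives. On the scale $\varepsilon^{-2}$ its data resemble Brownian paths. We estimate it in Hölder norms of exponent slightly above $1/2$, keeping track of the constant as the exponent approaches this critical value.

Several ingredients are known.

- The Lagrangian form of MHD as a wave equation along magnetic lines is classical [Ne, LXZ].
- The smoothness of the pressure in Lagrangian variables is due to Ebin and Marsden [EM]; see [Se] for Hölder spaces. We prove a version that is uniform in the torus.
- Wave maps in $1+1$ dimensions with rough data were studied in [KT, MNT, BLS].
- Young integration was applied to a wave equation in [QT], and differential equations on spaces of rough paths appear in [LQ].
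- Measuring a vector field through its integrals along a curve follows Catellier and Gubinelli [CG].

**Organisation of the paper.** Section 2 contains the notation and the statements. They are proved in Section 3, using estimates established in Section 4. Section 5 gives deterministic examples, and Appendix A contains a kernel bound.

## 2 Framework and results

### 2.1 Notations and definitions

- We work on a torus $\mathbb T=\mathbb R^d/\Lambda$, $d\ge2$. Functions on $\mathbb T$, including the pressure, are periodic functions on $\mathbb R^d$, and $C^\sigma$ denotes the usual Hölder norm on $\mathbb R^d$. Constants in Sections 2–4 do not depend on the lattice $\Lambda$.
- We write $f=\sum_k\hat f_ke^{ik\cdot x}$ and normalise the measure of $\mathbb T$, so that $\|f\|_{L^2}^2=\sum_k|\hat f_k|^2\le\|f\|_\infty^2$.
- $\Pi_k$ is the orthogonal projection onto $k^\perp$, and $k_\parallel=k\cdot e$.
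- For $\gamma\in(1/2,1]$ we set $K=(2\gamma-1)^{-1}\geq1$. The $\gamma$-Hölder seminorm of a path $f$ in a Banach space is $[f]$. Its scale-invariant version on $[0,\tau]$ is $\langle f\rangle_\tau=\tau^\gamma\,[f|_{[0,\tau]}]$.

The line integrals of the data are
$$W^\pm(s)=\int_0^sz_0^\pm(\cdot+s'e)\,ds'.$$

**Random data.** For $L\ge3$, take $\mathbb T=(\mathbb R/2\pi L\mathbb Z)^d$ and $e=e_d$. Let $S^\pm$ be Lipschitz maps from $\mathbb R^d$ to the nonnegative Hermitian matrices, independent of $L$, such that
$$S^\pm(-k)=\overline{S^\pm(k)},\quad S^\pm(k)k=0,\quad |S^\pm(k)|+|\nabla S^\pm(k)|\le C_n(1+|k|)^{-n}\ \text{ for all }n.\tag{H}$$
An example is $S^\pm(k)=n_\pm(k)|k|^2\Pi_k$, with $n_\pm$ even positive Schwartz functions. Let $\xi^+$ and $\xi^-$ be independent, real, centred, stationary Gaussian fields with
$$\mathbb E\big[\hat\xi^\pm_k(\hat\xi^\pm_k)^*\big]=L^{-d}S^\pm(k),\qquad k\in L^{-1}\mathbb Z^d.$$
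They are smooth and divergence free. The collision kernel is
$$J^\pm(k,q)=\big(k^{T}S^\mp(q)k\big)\,\operatorname{tr}\big(\Pi_{k+q}S^\pm(k)\big)\ge0.$$

### 2.2 Local existence

We use the following classical result. Its last sentence follows from the usual energy estimates, applied to differences of solutions and to derivatives in $\zeta$.

**Theorem 2.1** ([Sch, CKS]). *For smooth divergence-free $z_0=(z_0^+,z_0^-)$, equation (1.1) has a unique maximal smooth solution, defined on $[0,T^*(z_0))$. If $T^*(z_0)<\infty$, then $\|\nabla z(t)\|_\infty$ is unbounded on this interval. The function $\zeta\mapsto T^*(\zeta z_0)$ is lower semicontinuous, and the solution $z(t,x;\zeta)$ with data $\zeta z_0$ is jointly smooth on its domain.*

### 2.3 Main results

We begin with the deterministic criterion.

**Theorem 2.2.** *Let $m\ge2$ be an integer and $N=2m+2$. There are $c,C>0$, depending only on $d$ and $m$, with the following property. Let $\gamma\in(1/2,1]$, $T>0$, and let $z_0$ be smooth and divergence free. Assume that*
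$$\|W^\pm(s)\|_{C^N}\le\eta\Big(\frac s{2T}\Big)^\gamma\quad\text{for }0\le s\le2T,\qquad\text{where }\eta\le c\,(2\gamma-1).\tag{2.1}$$
*Then $T^*(\zeta z_0)>T$ for all $|\zeta|\le1$. Moreover, for $t\le T$, $|\zeta|\le1$ and $i+j\le m$,*
$$\|\nabla^i\partial_\zeta^jz^\pm(t;\zeta)\|_\infty\le C\|z_0^\pm\|_{C^N},\tag{2.2}$$
$$\|z^\pm(t;1)-z_0^\pm(\cdot\pm te)\|_\infty\le C\eta\,\|z_0^\pm\|_{C^N}.\tag{2.3}$$

The explicit dependence on $\gamma$ lets us treat square-root growth at the price of a logarithm.

**Corollary 2.3.** *Let $T\ge3$, and assume that $\|W^\pm(s)\|_{C^N}\le\mu\min(s,\sqrt s)$ for $0\le s\le2T$. If $4\mu\sqrt T\log T\le c$, the conclusions of Theorem 2.2 hold with $\eta=4\mu\sqrt T$.*

Our main theorem concerns random data.

**Theorem 2.4.** *Assume (H), and let $m\ge6$ and $A\ge d+4$. There are $c,C>0$, depending only on $d,m,A,S^\pm$, and events $\Omega_L$ with $\mathbb P(\Omega_L)\ge1-L^{-A}$, such that the following holds. Let $z_0^\pm=\varepsilon\xi^\pm$, where*
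$$3\le t\le L,\qquad 0<\varepsilon\le\varepsilon_t:=\frac{c}{\sqrt{t\log L}\,\log t}.$$
*Set $\delta=t^{-1}\log t+\varepsilon^2t(\log L)^7$.*

*(a) **Regularity.** On $\Omega_L$ we have $T^*(z_0)>t$, and*
$$\sup_{s\le t}\|z^\pm(s)\|_{C^m}\le C\varepsilon\sqrt{\log L},\qquad\|z^\pm(t)-z_0^\pm(\cdot\pm te)\|_\infty\le C\varepsilon^2\sqrt t\,\log L.$$

*(b) **The random walk law.** With $\sigma_\pm^2=\pi\int_{\mathbb R^d}\int_{e^\perp}J^\pm(k,q)\,dq\,dk$,*
$$\Big|\frac1{\varepsilon^4t}\,\mathbb E\Big[\mathbf 1_{\Omega_L}\|z^\pm(t)-z_0^\pm(\cdot\pm te)\|_{L^2}^2\Big]-\sigma_\pm^2\Big|\le C\delta.$$

*(c) **Energy transfer.** If $\varphi:\mathbb R^d\to\mathbb R$ is bounded by $1$ and $1$-Lipschitz, then*
$$\Big|\frac1{\varepsilon^4t}\,\mathbb E\Big[\mathbf 1_{\Omega_L}\sum_k\varphi(k)\big(|\hat z_k^\pm(t)|^2-|\hat z^\pm_k(0)|^2\big)\Big]-\pi\int_{\mathbb R^d}\int_{e^\perp}J^\pm(k,q)\big(\varphi(k+q)-\varphi(k)\big)\,dq\,dk\Big|\le C\delta.$$

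### 2.4 Discussion on the results

**Optimality of the time scale.** Let $L=\varepsilon^{-a}$ with $a\ge2$. Then $\delta\to0$ in the range $1\ll t\ll\varepsilon^{-2}|\log\varepsilon|^{-7}$. The constants $\sigma_\pm$ are positive for the example following (H). So (a) and (b) determine the relative distortion $\varepsilon\sqrt t$ from above and from below, and the exponent $2$ is optimal for the duration of the linear regime. The restriction $t\le L$ keeps a wave from meeting the same opposite wave twice.

**The collision integral.** The integral in (c) is the weak form of the three-wave collision term for the energy spectrum, as in the formal theory of [GNNP]. Since $q\in e^\perp$, there is no transfer in $k_\parallel$ at this order.

**What is not proved.** We do not remove the logarithms. In particular, (c) gives the first-order term of the kinetic evolution in $\varepsilon^2t$, as in [BGHS, DH1]. It does not assert that the kinetic equation holds when $\varepsilon^2t$ is of order one, which is questioned in [SNY]. We make no claim about blow-up at later times.

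## 3 Proofs of the main results

### 3.1 Proof of Theorem 2.2

We treat all amplitudes $\zeta$ at once by working in the Banach space
$$E=C^m([-1,1];\mathcal H),\qquad\mathcal H=C^{m+1/2}(\mathbb T;\mathbb R^d).$$
Let $T_*=\min_{|\zeta|\le1}T^*(\zeta z_0)$. By Theorem 2.1 the minimum is attained and positive. Fix $\tau\le2T$ with $\tau<2T_*$, and let $\mathcal T_\tau=\{(\ell,r):0\le\ell\le r\le\tau\}$.

**Organisation of the proof.** We first derive an equation in $E$ on $\mathcal T_\tau$, whose coefficient $\Gamma$ is constructed in Proposition 4.4. We then bound its data using Lemmas 4.1 and 4.3. The conclusion follows from the a priori estimate of Proposition 4.2.

**Reduction to a wave map.** Let $X_t$ be the flow of $v=(z^++z^-)/2$, and let $\Phi_s$ be the flow of the autonomous field $B(0,\cdot)$. Subtracting the two equations (1.1) gives
$$\partial_tB+v\cdot\nabla B=B\cdot\nabla v.$$
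Hence $B(t)\circ X_t$ and $(\nabla X_t)B(0)$ solve the same linear ODE with the same initial value, so they are equal. Therefore $G=X_t\circ\Phi_s$ satisfies
$$\partial_tG=v(t)\circ G,\qquad\partial_sG=B(t)\circ G.$$
Put $\ell=s-t$, $r=s+t$ and $Y(\ell,r)=G-\mathrm{id}-se$. Then $Y$ is a smooth map from $\mathcal T_\tau$ to $E$, with $Y(0,0)=0$ and
$$\partial_rY=\tfrac12z^+(t)\circ G,\qquad\partial_\ell Y=-\tfrac12z^-(t)\circ G.\tag{3.1}$$
Since $\partial_\ell t=-\frac12$ and $\partial_\ell G=\frac12(e-z^-)\circ G$, equation (1.1) yields
$$\partial_\ell\partial_rY=-\tfrac14\big(\partial_tz^+-e\cdot\nabla z^++z^-\cdot\nabla z^+\big)\circ G=\tfrac14(\nabla p)\circ G.$$
By Proposition 4.4, $-\nabla p=Q(z^+,z^-)$, where $Q$ is bilinear and commutes with translations. The translation $se$ in $G$ thus drops out. Using (3.1), we obtain
$$\partial_\ell\partial_rY=\Gamma(Y)(\partial_rY,\partial_\ell Y)\qquad\text{wherever }\|Y\|_E\le\rho,\tag{3.2}$$
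with $\Gamma$ and $\rho$ as in that proposition.

**Bound on the data.** Define
$$P(s)=\int_0^s(\partial_rY)(s',s')\,ds',\qquad M(s)=\int_0^s(\partial_\ell Y)(s',s')\,ds'.\tag{3.3}$$
Then $y(s):=Y(s,s)=\Phi_s-\mathrm{id}-se$ equals $P(s)+M(s)$. Let $\mathcal C(y)h$ denote the function $\zeta\mapsto\zeta\,h\circ(\mathrm{id}+y(\zeta))$. At $t=0$, (3.1) reads
$$dP=\tfrac12\,\mathcal C(y)\,dW^+,\qquad dM=-\tfrac12\,\mathcal C(y)\,dW^-.\tag{3.4}$$
An increment $W^\pm(s')-W^\pm(s)$ is a translate of $W^\pm(s'-s)$. So (2.1) gives $\langle W^\pm\rangle_{2T}\le\eta$ in $C^N$.

By Lemma 4.3, $\mathcal C$ is bounded and Lipschitz from the unit ball of $E$ to $\mathcal L(C^N,E)$. As long as $\langle y\rangle_{\tau'}\le1$, where $\tau'\le\tau$, Lemma 4.1(i) and rescaling give
$$\langle y\rangle_{\tau'}\le\langle P\rangle_{\tau'}+\langle M\rangle_{\tau'}\le C\eta\,\big(1+K\langle y\rangle_{\tau'}\big).$$
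Recall that $K\eta\le c$. For $c$ small the last term can be absorbed, and continuity in $\tau'$ shows that
$$\langle y\rangle_\tau+\langle P\rangle_\tau+\langle M\rangle_\tau\le C\eta.$$
By (3.4) we also have $\|P'\|_E\le C\|z_0^+\|_{C^N}$ and $\|M'\|_E\le C\|z_0^-\|_{C^N}$.

**Conclusion.** For $c$ small, Proposition 4.2 applies to (3.2). At the point $(\ell,r)=(0,2t)$, with $2t\le\tau$, it gives
$$\|Y\|_E\le C\eta,\quad\|\partial_rY-P'(2t)\|_E\le C\eta\|z_0^+\|_{C^N},\quad\|\partial_\ell Y-M'(0)\|_E\le C\eta\|z_0^-\|_{C^N}.\tag{3.5}$$
At this point $G=\mathrm{id}+te+Y$ and $|\nabla Y|\le1/2$. So the derivatives of $G^{-1}$ in $(\zeta,x)$ of orders $1$ to $m$ are bounded. Now (3.1) and (3.5) give (2.2).

Take $\zeta=1$ and $x'=G(x)$. Then
$$2P'(2t)(x)=z_0^+\big(x+2te+y(2t)(x)\big),\qquad-2M'(0)(x)=z_0^-(x).$$
The two arguments are within $C\eta$ of $x'+te$ and $x'-te$ respectively. Together with (3.1) and (3.5), this gives (2.3).

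These bounds hold for all $t\le T$ with $t<T_*$. If $T_*\le T$, then (2.2) contradicts the continuation criterion at a value of $\zeta$ attaining $T_*$. Hence $T_*>T$. ∎

### 3.2 Proof of Corollary 2.3

Take $\gamma=\frac12+\frac1{2\log T}\in(\frac12,1)$. Then $\min(s,\sqrt s)\le s^\gamma$ and $(2T)^\gamma\le4\sqrt T$. Since $2\gamma-1=1/\log T$, condition (2.1) holds with $\eta=4\mu\sqrt T$. ∎

### 3.3 Proof of Theorem 2.4

Let $\Omega_L$ be the event of Lemma 4.6. On it, the data $\varepsilon\xi$ satisfy the assumption of Corollary 2.3 with $T=t$ and $\mu=C\varepsilon\sqrt{\log L}$, provided that the constant $c$ in $\varepsilon_t$ is small. This proves (a).

We prove (b) and (c) for $z^+$. The proof for $z^-$ is obtained by exchanging the signs and replacing $e$ by $-e$.

**Reduction to the quartic term.** Put $w^\pm(t)=z^\pm(t,\cdot\mp te)$, and note that $|\hat w_k^\pm|=|\hat z_k^\pm|$. Let $F(\varepsilon)$ be either
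$$\sum_k|\hat w_k^+(t)-\hat w_k^+(0)|^2\qquad\text{or}\qquad\sum_k\varphi(k)\big(|\hat w_k^+(t)|^2-|\hat w_k^+(0)|^2\big).$$
Apply (2.2) to the data $\varepsilon_t\xi$, with $\zeta=\varepsilon/\varepsilon_t$. On $\Omega_L$ we get
$$\|\partial_\varepsilon^jw^+\|_\infty\le C\varepsilon_t^{1-j}\sqrt{\log L},\qquad j\le6,\quad|\varepsilon|\le\varepsilon_t.$$
By the Leibniz rule and Parseval's identity, $|F^{(6)}|\le C\varepsilon_t^{-4}\log L\le Ct^2(\log L)^7$. Taylor's formula gives
$$F(\varepsilon)=\varepsilon^3F_3+\varepsilon^4F_4+\varepsilon^5F_5+O\big(\varepsilon^6t^2(\log L)^7\big),$$
where $F_j$ is homogeneous of degree $j$ in $\xi$. There is no term of lower order, because the linear part of $w^+$ is constant in time. Both $\Omega_L$ and the law of $\xi$ are invariant under $\xi\mapsto-\xi$. Hence
$$\mathbb E[\mathbf 1_{\Omega_L}F(\varepsilon)]=\varepsilon^4\,\mathbb E[\mathbf 1_{\Omega_L}F_4]+O\big(\varepsilon^6t^2(\log L)^7\big).\tag{3.6}$$

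**Computation of the quartic term.** In Fourier variables, (1.1) becomes
$$\partial_t\hat w_k^\pm=-i\,\Pi_k\sum_qe^{\mp2itq_\parallel}\,(k\cdot\hat w_q^\mp)\,\hat w^\pm_{k-q}.$$
Write $a=\hat\xi^+$, $b=\hat\xi^-$, and $\hat w^+=\varepsilon a+\varepsilon^2a^{(2)}+\varepsilon^3a^{(3)}+O(\varepsilon^4)$. Then
$$a_k^{(2)}=-i\,\Pi_k\sum_q(k\cdot b_q)\,a_{k-q}\int_0^te^{-2isq_\parallel}ds,$$
$$a_k^{(3)}=-\sum_{q,q'}(k\cdot b_q)\big((k-q)\cdot b_{q'}\big)\,\Pi_k\Pi_{k-q}\,a_{k-q-q'}\int_0^t\!\!\int_0^se^{-2i(sq_\parallel+s'q'_\parallel)}ds'\,ds+\tilde a_k.$$
The term $\tilde a$ comes from the quadratic part of $w^-$. It is quadratic in $a$ and linear in $b$, so $\mathbb E[\overline{a_k}\cdot\tilde a_k]=0$ by independence. In cases (b) and (c) respectively,
$$F_4=\sum_k|a_k^{(2)}|^2,\qquad F_4=\sum_k\varphi(k)\Big(|a_k^{(2)}|^2+2\operatorname{Re}\big(\overline{a_k}\cdot a_k^{(3)}\big)\Big).$$

These formulas also define $F_4$ outside $\Omega_L$. The Leray projection is a contraction on $L^2$ and $H^1$, so $|F_4|\le Ct^2\|\xi\|_{C^2}^4$. By Lemma 4.6 and the Cauchy–Schwarz inequality,
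$$\mathbb E[\mathbf 1_{\Omega_L^c}|F_4|]\le CL^{2+d/2-A/2}\le C.\tag{3.7}$$

Set
$$D_t(\omega)=\Big|\int_0^te^{-2is\omega}ds\Big|^2=2\operatorname{Re}\int_0^t\!\!\int_0^se^{-2i(s-s')\omega}ds'\,ds.$$
We take expectations, using independence and $S^-(q)q=0$. In the formula for $a^{(3)}$ only $q'=-q$ contributes. We find
$$\mathbb E|a_k^{(2)}|^2=L^{-2d}\sum_qD_t(q_\parallel)\,\big(k^TS^-(q)k\big)\operatorname{tr}\big(\Pi_kS^+(k-q)\big),$$
$$2\operatorname{Re}\mathbb E\big[\overline{a_k}\cdot a_k^{(3)}\big]=-L^{-2d}\sum_qD_t(q_\parallel)\,\big(k^TS^-(q)k\big)\operatorname{tr}\big(\Pi_{k-q}S^+(k)\big).$$
The factor $k^TS^-(q)k$ is unchanged by $k\mapsto k+q$ and by $q\mapsto-q$. After summing over $k$, make the first substitution in the first formula and the second in the second. This gives
$$\mathbb EF_4=L^{-2d}\sum_{k,q}D_t(q_\parallel)\,h(k,q),$$
where $h=J^+$ in case (b), and $h(k,q)=J^+(k,q)(\varphi(k+q)-\varphi(k))$ in case (c).

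**Conclusion.** We have $k^TS^-(q)k=(k+q)^TS^-(q)(k+q)$, and the functions $u\mapsto u_iu_j\Pi_u$ are $C^1$ and homogeneous of degree two. By (H), $h$ is therefore Lipschitz, and $|h|+|\nabla h|$ decays faster than any power of $|(k,q)|$. Lemma 4.5 gives
$$\mathbb EF_4=\pi t\int_{\mathbb R^d}\int_{e^\perp}h(k,q)\,dq\,dk+O(\log t).$$
Combining this with (3.6) and (3.7), and dividing by $\varepsilon^4t$, proves (b) and (c). ∎

## 4 Estimates for wave maps, the pressure and the Gaussian data

### 4.1 Young estimates

Below, products stand for bilinear maps of norm at most one between Banach spaces. Part (i) is Young's inequality [Yo]. We recall its proof because we need the constant.

**Lemma 4.1.** *Let $I$ be an interval of length at most one.*

*(i) If $f$ is $\gamma$-Hölder and $g$ is $C^1$ on $I$, then $\big[\int f\,dg\big]\le(\sup|f|+K[f])\,[g]$.*

*(ii) Let $V,\Theta,Z$ be $C^1$ paths on $I$ with $dV=d\Theta\,V+dZ$ and $K[\Theta]\le1/4$. Then $[V]\le2[\Theta]\,|V(x_0)|+2[Z]$ for every $x_0\in I$.*

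*Proof.* (i) Consider the left Riemann sums on the dyadic partitions of $[x,x']\subset I$. Passing from $2^n$ to $2^{n+1}$ intervals changes the sum by at most $2^n[f][g](2^{-n-1}|x'-x|)^{2\gamma}$. Summing over $n$ gives
$$\Big|\int_x^{x'}f\,dg-f(x)\big(g(x')-g(x)\big)\Big|\le\frac{[f][g]\,|x'-x|^{2\gamma}}{2^{2\gamma}-2},$$
and $2^{2\gamma}-2\ge2\gamma-1$.

(ii) By (i) and $\sup|V|\le|V(x_0)|+[V]$, we have $[V]\le[\Theta]\,|V(x_0)|+2K[\Theta][V]+[Z]$. The middle term can be absorbed. ∎

### 4.2 Wave maps with oscillating data

**Proposition 4.2.** *Let $E$ be a Banach space. Let $\Gamma$ be a $C^2$ map from the ball $\{|y|\le\rho\}$ of $E$ to the bounded bilinear maps $E\times E\to E$, bounded together with its first two derivatives. There are $c_0,C>0$, depending only on $\rho$ and these bounds, with the following property.*

*Let $Y\in C^2(\mathcal T_\tau;E)$ satisfy (3.2) and $Y(0,0)=0$. Define $P,M$ by (3.3), and assume that $\theta:=\max(\langle P\rangle_\tau,\langle M\rangle_\tau)\le c_0/K$. Then, on $\mathcal T_\tau$,*
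$$|Y|\le6\theta,\qquad|\partial_rY(\ell,r)-P'(r)|\le C\theta\,|P'(r)|,\qquad|\partial_\ell Y(\ell,r)-M'(\ell)|\le C\theta\,|M'(\ell)|.$$

*Proof.* The statement is invariant under dilations of $(\ell,r)$, so we take $\tau=1$. Write $Y_r=Y(\cdot,r)$. Let $\mathcal N=\mathcal N(Y)$ be the smallest constant such that
$$|Y_r(\ell)-Y_r(\ell')|\le\mathcal N|\ell-\ell'|^\gamma,\qquad|Y_r(\ell)-Y_{r'}(\ell)|\le\mathcal N|r-r'|^\gamma,$$
$$|(Y_r-Y_{r'})(\ell)-(Y_r-Y_{r'})(\ell')|\le\mathcal N|\ell-\ell'|^\gamma|r-r'|^\gamma,$$
whenever all the points involved lie in $\mathcal T_1$. We claim that, for a small constant $c_1$,
$$K\mathcal N\le c_1\quad\Longrightarrow\quad\mathcal N\le3\theta.\tag{4.1}$$
Assume that $K\mathcal N\le c_1\le\rho/2$. Then $|Y|\le2\mathcal N\le\rho$, so (3.2) holds everywhere.

*Step 1: transport in $\ell$.* For $\ell\in[0,r]$, define paths in $\mathcal L(E)$ by
$$\Theta_r(\ell)=\int_r^\ell\Gamma(Y_r)(\,\cdot\,,dY_r),\qquad dU_r=d\Theta_r\,U_r,\qquad U_r(r)=\mathrm{Id}.$$
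For fixed $r$, equation (3.2) is a linear ODE in $\ell$ for $\partial_rY$. Hence
$$\partial_rY(\ell,r)=U_r(\ell)P'(r).\tag{4.2}$$
Lemma 4.1(i) gives $[\Theta_r]\le C(1+K\mathcal N)\mathcal N\le C\mathcal N$. For $c_1$ small, part (ii) then gives
$$[U_r]+\sup|U_r-\mathrm{Id}|\le C\mathcal N,\qquad\sup|U_r|\le2.\tag{4.3}$$

*Step 2: dependence on $r$.* Let $r'<r$ and $\beta=(r-r')^\gamma$, and work on $[0,r']$. Both $\sup|Y_r-Y_{r'}|$ and $[Y_r-Y_{r'}]$ are at most $\mathcal N\beta$. Since $\Gamma$ has two bounded derivatives,
$$\sup|\Gamma(Y_r)-\Gamma(Y_{r'})|+[\Gamma(Y_r)-\Gamma(Y_{r'})]\le C\mathcal N\beta.$$
Apply Lemma 4.1(i) to both terms of
$$d(\Theta_r-\Theta_{r'})=\big(\Gamma(Y_r)-\Gamma(Y_{r'})\big)(\,\cdot\,,dY_r)+\Gamma(Y_{r'})\big(\,\cdot\,,d(Y_r-Y_{r'})\big).$$
This gives $[\Theta_r-\Theta_{r'}]\le C(1+K\mathcal N)\mathcal N\beta\le C\mathcal N\beta$.

The difference $V=U_r-U_{r'}$ solves $dV=d\Theta_r\,V+dZ$, where $dZ=d(\Theta_r-\Theta_{r'})\,U_{r'}$. By Lemma 4.1(i) and (4.3), $[Z]\le C\mathcal N\beta$. Also $|V(r')|=|U_r(r')-U_r(r)|\le C\mathcal N\beta$. Lemma 4.1(ii) now gives
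$$\sup|U_r-U_{r'}|+[U_r-U_{r'}]\le C\mathcal N(r-r')^\gamma\quad\text{on }[0,r'].\tag{4.4}$$

*Step 3: integration in $r$.* For $\ell\le r'\le r$, (4.2) gives
$$Y_r(\ell)-Y_{r'}(\ell)=\int_{r'}^rU_u(\ell)\,dP(u).$$
By (4.3), (4.4) and Lemma 4.1(i), the norm of this integral is at most $(2+CK\mathcal N)\theta\beta$.

For $\ell,\ell'\le r'$, the path $u\mapsto U_u(\ell)-U_u(\ell')$ has supremum and Hölder seminorm at most $C\mathcal N|\ell-\ell'|^\gamma$. So the rectangular increment of $Y$ is at most $CK\mathcal N\theta\beta|\ell-\ell'|^\gamma$. For $c_1$ small, both constants are at most $3\theta$.

The reflection $(\ell,r)\mapsto(1-r,1-\ell)$ preserves the form of the equation. It exchanges the two arguments of $\Gamma$ and the roles of $P$ and $M$. The same argument therefore bounds the increments in $\ell$, and (4.1) is proved.

*Step 4: continuity.* Take $c_0=c_1/4$, so that $3\theta<c_1/K$. For $0<\lambda\le1$, the data of $Y(\lambda\,\cdot)$ have seminorms at most $\theta$, so (4.1) applies to this map. Since $Y$ is $C^2$, the function $\lambda\mapsto\mathcal N(Y(\lambda\,\cdot))$ is continuous and tends to $0$ as $\lambda\to0$. It avoids the interval $(3\theta,c_1/K]$, so $\mathcal N(Y)\le3\theta$. The conclusions follow from $|Y|\le2\mathcal N$, (4.2), (4.3) and their reflected versions. ∎

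### 4.3 The pressure in Lagrangian variables

Let $\mathcal H$ and $E$ be as in Section 3.1. We say that a map on a ball is *of class $C^{j,1}$* if it is bounded together with its first $j$ derivatives and the last of them is Lipschitz. By the chain rule, a map of class $C^{m+j,1}$ from a ball of $\mathcal H$ to a Banach space $\mathcal Z$ induces, pointwise in $\zeta$, a map of class $C^{j,1}$ from the corresponding ball of $E$ to $C^m([-1,1];\mathcal Z)$.

**Lemma 4.3.** *The map $y\mapsto\big(h\mapsto h\circ(\mathrm{id}+y)\big)$ is of class $C^{j,1}$ from the unit ball of $\mathcal H$ to $\mathcal L(C^{m+j+2},\mathcal H)$. In particular, $\mathcal C$ is bounded and Lipschitz from the unit ball of $E$ to $\mathcal L(C^N,E)$.*

*Proof.* The chain rule gives $\|h\circ(\mathrm{id}+y)\|_{\mathcal H}\le C\|h\|_{C^{m+1}}$. The $i$-th derivative in $y$ is the multilinear form $(\nabla^ih)\circ(\mathrm{id}+y)$. Since $C^{m+1/2}$ is an algebra, the first assertion follows from Taylor's formula with a remainder of order $j+1$. The second is the case $j=m$. ∎

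**Proposition 4.4.** *There is a bilinear operator $Q$, commuting with translations, such that $-\nabla p=Q(z^+,z^-)$ for smooth solutions of (1.1), and which has the following property. For $g=\mathrm{id}+y$, set*
$$\Gamma(y)(V,V')=Q(V\circ g^{-1},V'\circ g^{-1})\circ g.$$
*Then $\Gamma$, acting pointwise in $\zeta$, satisfies the assumptions of Proposition 4.2 on $E$. The radius $\rho$ and the bounds depend only on $d$ and $m$.*

*Proof.* Taking the divergence of (1.1) gives
$$-\Delta p=\partial_lz_i^+\,\partial_iz_l^-=\partial_i\partial_l(z_i^+z_l^-).$$
Let $R=(1-\Delta)^{-1}$. On functions of mean zero, $\Delta^{-1}=-R+R\Delta^{-1}$. Iterating this identity $n$ times shows that we may take
$$Q(u,u')=-\sum_{j=1}^nR^j\nabla(\partial_lu_i\,\partial_iu_l')+\kappa_{il}*(u_iu_l').\tag{4.5}$$
Here $\kappa_{il}$ is the kernel on $\mathbb R^d$ of $R^n\nabla\Delta^{-1}\partial_i\partial_l$, and $n$ is large in terms of $d$ and $m$. It suffices to show that, after conjugation by $g$, both terms are of class $C^{m+2,1}$ in $y\in\mathcal H$, as bilinear maps on $\mathcal H$.

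*The first term.* For small $y$, the map $g$ is a diffeomorphism. Conjugation turns $\partial_i$ into
$$\partial_i^g=\sum_l[(\mathrm{Id}+\nabla y)^{-1}]_{li}\,\partial_l.$$
The coefficients are convergent power series in $y$, with values in the algebra $C^{m-1/2}$. Thus $\partial_i^g$ is analytic in $y$, both as an operator $C^{m+1/2}\to C^{m-1/2}$ and as an operator $C^{m-1/2}\to C^{m-3/2}$.

By Schauder's theorem on $\mathbb R^d$, the operator $1-\Delta:C^{m+1/2}\to C^{m-3/2}$ is an isomorphism, and its inverse preserves periodicity. A Neumann series shows that $(1-\sum_i(\partial_i^g)^2)^{-1}$, which is the conjugate of $R$, is analytic for small $y$. The first term of (4.5) is built from these operators, so it is analytic with values in the bilinear maps on $\mathcal H$. All norms are taken on $\mathbb R^d$, so the radius and the bounds do not depend on the lattice.

*The second term.* Its conjugate is $h\circ g$, where
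$$h(x)=\int_{\mathbb R^d}\kappa_{il}\big(x-g(x')\big)\,V_i(x')V_l'(x')\det\nabla g(x')\,dx'.$$
By Appendix A, $|\nabla^j\kappa_{il}(x)|\le C(1+|x|)^{-d-1}$ for $j\le2n-d-2$. Since $|g(x')-x'|\le1$, we may differentiate under the integral in $x$ and in $y$. For $n$ large, $y\mapsto h$ is therefore of class $C^{m+2,1}$, with values in the bilinear maps $\mathcal H\times\mathcal H\to C^{2m+4}$. Lemma 4.3 with $j=m+2$ completes the proof. ∎

### 4.4 Resonant sums and Gaussian line integrals

Recall that $D_t(\omega)=\sin^2(t\omega)/\omega^2$. Parseval's identity, for an interval of length $2t$ in a circle of length $2\pi L$, gives
$$L^{-1}\sum_{\omega\in L^{-1}\mathbb Z}D_t(\omega)=\pi t,\qquad0\le t\le\pi L.\tag{4.6}$$

**Lemma 4.5.** *Let $h$ be Lipschitz on $\mathbb R^{2d}$, with $|h|+|\nabla h|\le C(1+|k|+|q|)^{-2d}$. For $3\le t\le L$,*
$$L^{-2d}\sum_{k,q\in L^{-1}\mathbb Z^d}D_t(q_\parallel)\,h(k,q)=\pi t\int_{\mathbb R^d}\int_{e^\perp}h(k,q)\,dq\,dk+O(\log t).$$

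*Proof.* The function $H(\omega)=\int_{\mathbb R^d}\int_{e^\perp}h(k,q+\omega e)\,dq\,dk$ is bounded and Lipschitz. For fixed $q_\parallel=\omega$, the Riemann sum in the other $2d-1$ variables equals $H(\omega)+O(1/L)$, uniformly in $\omega$. By (4.6), these errors contribute $O(t/L)$, and $H(0)$ contributes $\pi tH(0)$. The remainder is at most
$$CL^{-1}\sum_{\omega\ne0}\min\big(t^2|\omega|,\,|\omega|^{-1},\,|\omega|^{-2}\big).$$
The ranges $|\omega|\le1/t$, $1/t<|\omega|\le1$ and $|\omega|>1$ contribute $O(1)$, $O(\log t)$ and $O(1)$ respectively. ∎

**Lemma 4.6.** *Assume (H). There is an event $\Omega_L$, invariant under $\xi\mapsto-\xi$ and of probability at least $1-L^{-A}$, on which*
$$\|\xi^\pm\|_{C^N}\le C\sqrt{\log L},\qquad\Big\|\int_0^s\xi^\pm(\cdot+s'e)\,ds'\Big\|_{C^N}\le C\sqrt{\log L}\,\min(s,\sqrt s)$$
*for all $0\le s\le2L$. Moreover $\mathbb E\|\xi^\pm\|_{C^2}^8\le CL^d$.*

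*Proof.* Let $f$ be either $\xi^\pm$ or $s^{-1/2}\int_0^s\xi^\pm(\cdot+s'e)\,ds'$, with $s$ an integer in $[1,2L]$. For every multi-index $\alpha$, we have $\mathbb E|\partial^\alpha f(x)|^2\le C_\alpha$. In the first case this follows from (H). In the second case, summing first over the transverse frequencies and then using (4.6),
$$\mathbb E|\partial^\alpha f(x)|^2\le\frac4{sL^d}\sum_k|k|^{2|\alpha|}\operatorname{tr}S^\pm(k)\,D_{s/2}(k_\parallel)\le C_\alpha.$$

On a unit cube $\mathcal Q$, Sobolev's inequality gives $\|f\|_{C^N(\mathcal Q)}\le C\sum_{|\alpha|\le N+d+1}\int_{\mathcal Q}|\partial^\alpha f|$. Since $f$ is Gaussian,
$$\big(\mathbb E\|f\|_{C^N(\mathcal Q)}^n\big)^{1/n}\le C\sqrt n,\qquad n\ge2.$$
Taking $n=8$ and summing over $O(L^d)$ cubes gives the moment bound.

Now take $n=A'\log L$. By Markov's inequality, $\|f\|_{C^N(\mathcal Q)}\le C\sqrt{A'\log L}$ outside an event of probability $L^{-A'}$. There are $O(L^{d+1})$ pairs $(f,\mathcal Q)$. Let $\Omega_L$ be the event that all these bounds hold, with $A'$ large enough. Non-integer values of $s$ are covered by the bound on $\xi^\pm$. ∎

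## 5 Examples

### 5.1 Data with slowly growing line integrals

Theorem 2.2 uses no probability. Suppose that $\|W^\pm(s)\|_{C^N}\le\varepsilon s^\gamma$ for all $s\geq0$, with $\gamma\in(1/2,1]$. Then $T^*(z_0)\ge c_\gamma\,\varepsilon^{-1/\gamma}$, uniformly in the torus.

### 5.2 A Diophantine background field

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^d$, and assume that $|k\cdot e|\ge c|k|^{-\nu}$ for all $k\in\mathbb Z^d\setminus\{0\}$. Let $z_0^\pm=\varepsilon f^\pm$, where $f^\pm$ are arbitrary smooth divergence-free fields of mean zero. Then $f^\pm=e\cdot\nabla\psi^\pm$ with $\psi^\pm$ smooth, so
$$\|W^\pm(s)\|_{C^N}=\varepsilon\,\|\psi^\pm(\cdot+se)-\psi^\pm\|_{C^N}\le C\varepsilon\min(s,1).$$
Corollary 2.3 gives $T^*(z_0)\ge c\,\varepsilon^{-2}|\log\varepsilon|^{-2}$ for small $\varepsilon$.

### 5.3 Data that are constant along the field

Let $d=3$ and $e=e_3$, and let $f^\pm$ be horizontal and independent of $x_3$. Then (1.1) reduces to planar ideal MHD without a background field. The solution with data $\varepsilon f$ is $\varepsilon z(\varepsilon t)$, where $z$ is the solution with data $f$. Thus $T^*(\varepsilon f)=T^*(f)/\varepsilon$, and unless $f$ is stationary the linear regime ends at a time of order $\varepsilon^{-1}$. Some cancellation along $e$ is therefore necessary for (2.3) to hold on longer times.

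## Appendix A. The low-frequency pressure kernel

The symbol of $\kappa_{il}$ is $\sqrt{-1}\,k\,k_ik_l\,|k|^{-2}(1+|k|^2)^{-n}$. Split it with a smooth dyadic partition of unity, and let $\kappa^\lambda$ be the kernel of the piece supported in $|k|\sim\lambda$, $\lambda\in2^{\mathbb Z}$. Integration by parts gives
$$|\nabla^j\kappa^\lambda(x)|\le C\lambda^{d+1+j}(1+\lambda)^{-2n}(1+\lambda|x|)^{-d-2}.$$
If $j\le2n-d-2$, the sum over $\lambda>1$ is at most $C(1+|x|)^{-d-2}$. The sum over $\lambda\le1$ is bounded, and for $|x|\ge1$ it is at most
$$C\sum_{\lambda\le1/|x|}\lambda^{d+1}+C|x|^{-d-2}\sum_{\lambda>1/|x|}\lambda^{-1}\le C|x|^{-d-1}.$$
This is the bound used in Proposition 4.4. In particular $\kappa_{il}$ is integrable, so convolution with it acts on periodic functions as the stated Fourier multiplier.
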